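\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\orb}{\operatorname{orb}}

\begin{document}

\title{The range of $1$-bounded entropy in free group factors}
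\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The random matrix solution of the Peterson--Thom conjecture shows that every nonamenable subalgebra $Q$ of a free group factor has $h(Q:L(\F_r))>0$, where $h$ is the $1$-bounded entropy. We determine the exact range of this quantity. For every $c\in(0,\infty)$ there is a finitely generated irreducible subfactor $Q\leq L(\F_r)$ with $h(Q)=h(Q:L(\F_r))=c$. This answers a question of Peterson in the negative and produces von Neumann algebras with $0<h<\infty$. It also shows that a nonamenable subfactor of a free group factor need not be an interpolated free group factor, and may have trivial fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Subgroups of free groups are free, and much of the work on free group factors asks how far this fact carries over to von Neumann subalgebras. Its most optimistic analogue would say that every nonamenable subfactor of $L(\F_r)$ is an interpolated free group factor in the sense of Dykema and R\u{a}dulescu \cite{Dyk94,Rad94}. Many consequences of that statement have been verified. Such a subfactor is prime \cite{Oza04} and has no Cartan subalgebra \cite{OP10}. Moreover, as Peterson and Thom conjectured \cite{PT11}, it is not generated by two amenable subalgebras with diffuse intersection.

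The last result was proved through the $1$-bounded entropy, which is implicit in Jung's work \cite{Jun07} and was defined by Hayes \cite{Hay18}. For $Q\leq M$, the number $h(Q:M)$ measures how many matrix approximations of $Q$, counted up to unitary conjugacy, extend to approximations of $M$. One writes $h(Q)=h(Q:Q)$. Amenable algebras have entropy zero, while interpolated free group factors have infinite entropy. The main theorem of \cite{Hay22} reduces the Peterson--Thom conjecture to the statement
\begin{equation}\label{E:CPE}
h(Q:L(\F_r))>0\quad\text{for every diffuse nonamenable }Q\leq L(\F_r),
\end{equation}
and reduces \eqref{E:CPE} to strong convergence of tensor products of random matrices. That convergence was established by Belinschi--Capitaine \cite{BeC22} and Bordenave--Collins \cite{BoC23}. Hayes, Jekel and Kunnawalkam Elayavalli \cite{HJK25} then extended \eqref{E:CPE} to interpolated free group factors and derived several structural results from it.

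This leaves open how large the entropy in \eqref{E:CPE} must be. The natural guess is that it is always infinite. Indeed, no tracial von Neumann algebra with $0<h(M)<\infty$ appears to have been known (see \cite[Section 1.1]{HJK21}). Infinite entropy is also what a positive answer to the following question of Peterson would give for $h(Q)$. The question is recorded in \cite[Question 1.11]{Hay18}, and $\delta_0$ denotes Voiculescu's microstates free entropy dimension.

\begin{question}\label{Q:Peterson}
Must a finitely generated nonamenable subalgebra of a free group factor have a finite self-adjoint generating set with $\delta_0>1$?
\end{question}

We show that the guess is wrong, and that positivity is the only constraint on the value of the entropy.

\begin{thm}\label{T:main}
Let $r\in\{2,3,\dots,\infty\}$ and $c\in(0,\infty)$. There is a finitely generated subfactor $Q\leq L(\F_r)$ with $Q'\cap L(\F_r)=\C$ and
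\[
h(Q)=h(Q:L(\F_r))=c.
\]
Consequently, the set of values of $h(Q:L(\F_r))$ on diffuse nonamenable $Q\leq L(\F_r)$ is exactly $(0,\infty]$.
\end{thm}

\begin{cor}\label{C:main}
The factor $L(\F_r)$ contains continuum many pairwise nonisomorphic, nonamenable, irreducible subfactors $Q$ with the following properties.
\begin{enumerate}[(i)]
\item $Q$ is not isomorphic to $L(\F_t)$ for any $t\in(1,\infty]$.
\item The fundamental group of $Q$ is trivial.
\item $Q$ is finitely generated, and every finite self-adjoint generating set of $Q$ has $\delta_0\leq1$.
\end{enumerate}
In particular, Question \ref{Q:Peterson} has a negative answer.
\end{cor}

Subfactors of finite entropy are also plentiful.

\begin{thm}\label{T:dense}
Let $r\in\{2,3,\dots,\infty\}$, let $\Omega\subseteq L(\F_r)$ be finite, and let $\eps>0$. There is an irreducible subfactor $Q\leq L(\F_r)$ with $0<h(Q:L(\F_r))\leq h(Q)<\infty$ and $\|x-E_Q(x)\|_2<\eps$ for all $x\in\Omega$.
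\end{thm}

Both theorems come from the following statement about group von Neumann algebras. Throughout, $\Lambda$ is the direct sum of countably many copies of the group of finitely supported permutations of $\N$. Thus $\cR=L(\Lambda)$ is the hyperfinite $\mathrm{II}_1$ factor. We write $a_1,a_2,\dots$ for the free generators of a free group.

\begin{thm}\label{T:general}
Fix $D\in\N$ and $\eps\in(0,1)$, and set $M=L(\Lambda*\F_{4D+2})$. There are a countable, locally virtually free group $G\geq\Lambda*\F_{2D}$ and a trace-preserving embedding $\pi\colon L(G)\to M$ such that:
\begin{enumerate}[(i)]
\item $\pi$ is the identity on $\cR$, and $\|\pi(a_j)-a_j\|_2\leq\eps$ for $1\leq j\leq 2D$;
\item $h(L(G))\leq C_D(1+\log(1/\eps))$, where $C_D$ depends only on $D$;
\item $L(G)$ is a finitely generated $\mathrm{II}_1$ factor;
\item $\pi(L(G))\leq M$ is existential in the sense of Definition \ref{D:existential}.
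\end{enumerate}
\end{thm}

Here is the idea of the proof. The group $G$ is an increasing union of groups $G_m$. Each $G_m$ is generated by $\Lambda$ and about $2^m$ letters, all commuting with a subgroup of $\Lambda$ of order $4^m$. So $n\times n$ microstates for $G_m$ depend on about $2^{-m}n^2$ parameters. If the letters of $G_0$ are words of length $N_m$ in the letters of $G_m$, then the entropy is at most a constant times $\limsup_m 2^{-m}\log N_m$. For finite entropy, then, the words should be short.

To embed $L(G)$, on the other hand, we perturb an embedding of $L(G_m)$ into one that extends to $L(G_{m+1})$, and for this the words should be long. Using words of length $k$ at this step moves the letters of $G_m$ by about $k^{-1/2}$, and the letters of $G_0$ by about $(N_m/k)^{1/2}$. We therefore need $k$ slightly larger than $N_m$, so that $N_{m+1}\approx N_m^2$. The number of parameters halves while $\log N_m$ doubles, and the two requirements are just compatible.

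The perturbations come from the trace-preserving flow introduced by OpenAI in the proof that the free group factors are isomorphic \cite{OAI26}. That flow has antecedents in Voiculescu's cyclomorphy \cite{Voi02}. Proposition \ref{P:flow} adapts it to groups with torsion, and its proof follows \cite[Section 3]{OAI26}. The use of words with free prefixes to find small cocycles is also from \cite{OAI26}. A related limiting construction appears in Shlyakhtenko's work on Fuchsian groups \cite{Shl26}. In \cite{OAI26} the words are chosen adaptively, with no bound on their length. The new ingredients here are the tower of groups and the two square-root estimates (Lemmas \ref{L:cocycle} and \ref{L:propagate}) that keep the words short enough. We do not use the isomorphism theorem itself.

The paper is organized as follows. Section \ref{S:background} contains background. In Section \ref{S:groups} we define $G$ and bound its entropy. Section \ref{S:perturb} constructs the perturbations and estimates them. The main theorems are proved in Section \ref{S:proofs}, and Section \ref{S:close} has some final comments.

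\section{Background}\label{S:background}

\subsection{General conventions and notation}
All von Neumann algebras carry a faithful normal tracial state $\tau$. All embeddings and automorphisms are unital and trace-preserving. We write $N\leq M$ for a von Neumann subalgebra, $E_N$ for the conditional expectation onto it, and $\|x\|_p=\tau(|x|^p)^{1/p}$. Group elements are identified with the corresponding unitaries in the group von Neumann algebra, and $\lambda$ denotes the left regular representation. For a set $I$, let $\R[I]$ be the space of finitely supported real functions on $I$, with the $\ell^2$-norm and basis $(\one_i)_{i\in I}$.

We use three results on free group factors \cite{Dyk93,Dyk94,Rad94}. First, $\cR*L(\F_d)\cong L(\F_{d+1})$ for $d\in\N\cup\{\infty\}$. Second, $L(\F_t)^s\cong L(\F_{1+(t-1)/s^2})$. Third, if $1<t<2$, then
\begin{equation}\label{E:Dykema}
L(\F_t)*(L^\infty[0,1]\oplus\C)\cong L(\F_2),
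\end{equation}
where the summand $\C$ has trace $\sqrt{t-1}$.

\subsection{Microstates and $1$-bounded entropy}
Let $x=(x_j)_{j\in J}$ be a family of contractions generating $M$. Given a weak$^*$-neighborhood $\cO$ of the $*$-distribution of $x$, let $\Gamma^{(n)}(\cO)$ be the set of families of contractions in $M_n(\C)^J$ whose $*$-distribution lies in $\cO$. For a finite list $F$ of indices, set
\[
d_F^{\orb}(A,B)=\inf_{V\in\cU(n)}\Big(\sum_{j\in F}\|VA_jV^*-B_j\|_2^2\Big)^{1/2},\qquad
h_\gamma(F)=\inf_{\cO}\limsup_{n\to\infty}\frac1{n^2}\log S_\gamma\big(\Gamma^{(n)}(\cO),d_F^{\orb}\big),
\]
where $S_\gamma$ is the largest size of a $\gamma$-separated subset. If a subfamily $(x_j)_{j\in I}$ generates a diffuse $N\leq M$, then $h(N:M)$ is the supremum of $h_\gamma(F)$ over $\gamma>0$ and finite lists $F$ from $I$. This does not depend on the generating families \cite[Theorem A.9]{Hay18}. We need the following properties of diffuse algebras; see \cite[Section 2.2]{HJK25} for P1--P3 and \cite[Proposition 1.3]{HJK21} for P4.
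\begin{enumerate}[{\bf P1:}]
\item $h(N_1:M_1)\leq h(N_2:M_2)$ whenever $N_1\leq N_2\leq M_2\leq M_1$.
\item $h(N:M)=h(N:M^\omega)$ for any free ultrafilter $\omega$.
\item $h(M)=0$ if $M$ is amenable, and $h(M)=\infty$ if $M$ has a finite self-adjoint generating set with $\delta_0>1$. Also $h(L(\F_t))=\infty$ for $t\in(1,\infty]$ (see \cite[Section 1]{Hay18}).
\item $h(M^s)=s^{-2}h(M)$ if $M$ is a $\mathrm{II}_1$ factor and $s>0$.
\end{enumerate}

\begin{lem}\label{L:semicont}
Let $a$ be a finite tuple of contractions in $M$ with $W^*(a)$ diffuse and $h(W^*(a):M)>c$. There is a $\gamma>0$ such that $h(Q:M)>c$ for every diffuse $Q\leq M$ containing a tuple of contractions $a'$ with $\sum_j\|a_j-a_j'\|_2^2<\gamma^2$.
\end{lem}

\begin{proof}
Take $x$ to be the family of all contractions in $M$, and choose $\gamma$ with $h_{3\gamma}(a)>c$. For small enough $\cO$, the $a$-coordinates and the $a'$-coordinates of any microstate in $\Gamma^{(n)}(\cO)$ are within distance $\gamma$ of each other. So a set of microstates that is $3\gamma$-separated for $d_a^{\orb}$ is $\gamma$-separated for $d_{a'}^{\orb}$. Hence $h_\gamma(a')>c$.
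\end{proof}

\subsection{Existential inclusions}
\begin{defn}\label{D:existential}
An inclusion $N\leq M$ is \emph{existential} if the diagonal embedding of $N$ into some ultrapower $N^\omega$ extends to an embedding of $M$.
\end{defn}

An iterated ultrapower is an ultrapower, so a composition of existential inclusions is existential. Existential inclusions of $\mathrm{II}_1$ factors are also stable under amplification. By P1 and P2,
\begin{equation}\label{E:existential}
h(N:M)=h(N)\quad\text{if $N\leq M$ is existential and $N$ is diffuse.}
\end{equation}
Popa proved that if $N$ is a $\mathrm{II}_1$ factor and $\omega$ is a free ultrafilter on $\N$, then every separable subalgebra of $N^\omega$ is free from some Haar unitary in $N^\omega$ \cite{Pop95}. Conjugating a copy of $B$ in $N^\omega$ by such a unitary gives the following.

\begin{lem}\label{L:Popa}
Let $N$ be a separable $\mathrm{II}_1$ factor, and let $B$ be separable and embeddable in $\cR^\omega$. Then $N\leq N*B$ is existential.
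\end{lem}

\section{A tower of groups with finite entropy}\label{S:groups}

Fix $D$ and $\eps$ as in Theorem \ref{T:general}.

\subsection{The groups}
Write $\Lambda=\bigoplus_{j\geq1}\Lambda_j$, where each $\Lambda_j$ is the group of finitely supported permutations of $\N$. Let $Z_j\leq\Lambda_j$ be generated by the cycle $(1\,2\,3\,4)$. Set $\Sigma_m=Z_1\times\dots\times Z_m$, so that $|\Sigma_m|=4^m$ and $\Sigma_0=\{e\}$.

A \emph{separator} in $\Lambda_{m+1}$ is the involution that, for some $l\geq1$, exchanges $j$ and $4l+j$ for $j=1,2,3,4$ and fixes all other points. For separators $b,b'\in\Lambda_{m+1}$ and $\sigma\in\Sigma_{m+1}$, looking at supports shows that
\begin{equation}\label{E:separator}
b\notin\Sigma_{m+1},\qquad\text{and}\qquad b\sigma b'\in\Sigma_{m+1}\ \text{ only if }\ b=b'\text{ and }\sigma\in\Sigma_m.
\end{equation}

Let $D_m=2^m(D+1)-1$, so that $D_0=D$ and $D_{m+1}=2D_m+1$. Let $X_m$ be a set of $2D_m$ \emph{letters}, and define
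\[
G_m=\big\langle\Lambda,X_m\ \big|\ x\sigma=\sigma x\ \text{ for }x\in X_m,\ \sigma\in\Sigma_m\big\rangle.
\]
We identify $X_0$ with $\{a_1,\dots,a_{2D}\}$, so that $G_0=\Lambda*\F_{2D}$. Each $G_m$ is a multiple HNN extension of $\Lambda$. A \emph{pinch} is a subword $x^{\pm1}\sigma x^{\mp1}$ with $x\in X_m$ and $\sigma\in\Sigma_m$. By Britton's lemma \cite[Section IV.2]{LS77}, a word that contains a letter and has no pinch represents an element outside $\Lambda$.

We will embed $L(G)$ in the algebra of one large group. Let $G_*$ be obtained from $\Lambda$ by adjoining two letters that commute with a fixed subgroup of order $3$. Set
\[
H=G_**_\Lambda G_0*_\Lambda G_1*_\Lambda G_2*_\Lambda\cdots.
\]

\begin{lem}\label{L:ambient}
There is an isomorphism $L(H)\cong L(\Lambda*\F_{4D+2})$ that is the identity on $\cR$ and on $a_1,\dots,a_{2D}$.
\end{lem}

\begin{proof}
We have $H=\F_{2D}*H'$, where $H'$ is generated by $\Lambda$ and the letters outside $X_0$. Each such letter $x$ is required to commute with a finite group $\Sigma_x$. So $H'=\F(I)\rtimes\Lambda$, where $\F(I)$ is the free group on the $\Lambda$-set $I=\bigsqcup_x\Lambda/\Sigma_x$. Hence $L(H')\cong\Phi(\ell^2_\R(I))\rtimes\Lambda$, where $\Phi$ is Voiculescu's free Gaussian functor \cite{VDN92}. The Hilbert $\cR$-module $\ell^2(I)$ has dimension
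\[
\sum_x|\Sigma_x|^{-1}=\frac23+\sum_{m\geq1}2D_m4^{-m}=2D+2.
\]
Since $\cR$ is a factor, $\ell^2(I)\cong\ell^2(\Lambda)^{\oplus(2D+2)}$ as unitary representations.

The underlying orthogonal representations are then equivalent as well. Indeed, if $J_1,J_2$ are two conjugations commuting with a unitary representation, then a Borel square root $V$ of $J_2J_1$ commutes with the representation and satisfies $VJ_1V^*=V^2J_1=J_2$. Thus $L(H')\cong L(\Lambda*\F_{2D+2})$ by an isomorphism fixing $\cR$.
\end{proof}

\subsection{The connecting words}
Define recursively, starting from $P_0=1$,
\begin{equation}\label{E:parameters}
\begin{aligned}
k_m&=\big\lceil2^{22}\,4^{m+1}D_m^4\,\eps^{-2}P_m\big\rceil, & n_m&=2k_m(4D_m+1),\\
L_m&=9\,|X_{m+1}|\,n_m\log_2n_m, & P_{m+1}&=P_mL_m.
\end{aligned}
\end{equation}

\begin{lem}\label{L:growth}
We have $\log P_m\leq C(1+\log(1/\eps))\,2^m$, where $C$ depends only on $D$.
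\end{lem}

\begin{proof}
Put $A=1+\log(1/\eps)$ and $\ell_m=\log P_m$. Let $C$ denote constants depending only on $D$. Then
\[
\log n_m\leq\ell_m+CA(m+1),\qquad \ell_{m+1}\leq2\ell_m+CA(m+1)+\log\log_2n_m.
\]
Bounding the last term by $\log n_m$ gives $\ell_{m+1}\leq3\ell_m+CA(m+1)$, so $\ell_m\leq CA3^m$. It follows that $\log\log_2n_m\leq CA(m+1)$. Hence $\ell_{m+1}\leq2\ell_m+CA(m+1)$, and so $\ell_m\leq CA2^m$.
\end{proof}

Fix $m$. Split $X_m=U_m\sqcup V_m$ with $|U_m|=|V_m|=D_m$. Write $X_{m+1}=\{x_0,x_1,\dots,x_E\}$, where $E=4D_m+1$. For $u\in X_m$, let $\kappa=2$ if $u\in U_m$ and $\kappa=k_m$ if $u\in V_m$. Define
\begin{equation}\label{E:word}
w_u=b_1y_1b_2y_2\cdots b_ny_n\in G_{m+1},\qquad n=2\kappa E\leq n_m.
\end{equation}
Here $y_i=x_0$ for odd $i$, and $y_2,y_4,\dots,y_n$ run $\kappa$ times through $x_1,\dots,x_E$. The $b_i$ are separators in $\Lambda_{m+1}$, chosen so that no separator is used twice, either within one word or in different words. The \emph{prefixes} of $w_u$ are the elements $p_i=b_1y_1\cdots y_{i-1}b_i$.

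Each $w_u$ commutes with $\Sigma_m$. So there is a homomorphism $\iota_m\colon G_m\to G_{m+1}$ that is the identity on $\Lambda$ and sends $u$ to $w_u$.

\begin{lem}\label{L:words}
\begin{enumerate}[(i)]
\item The homomorphism $\iota_m$ is injective.
\item The prefixes of even index of all the words $w_u$, $u\in X_m$, freely generate a free group $F$. The subgroup generated by $F$ and $Z_{m+1}$ is their free product, and it meets $\Lambda$ in $Z_{m+1}$.
\item Let $T$ be a set of positions in one word $w_u$, all carrying the same letter. Then $\|\sum_{i\in T}\lambda(p_i)\|\leq3|T|^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take a word in $G_m$ that contains a letter and has no pinch, and substitute $w_u$ for each $u$. Pinches can occur only at junctions $w_ugw_{u'}^{-1}$ or $w_u^{-1}gw_{u'}$ with $g\in\Lambda$. Suppose there is one, and remove it. This leaves an element $b\sigma b'$ between the next two letters, where $b,b'$ are separators of $w_u,w_{u'}$ and $\sigma\in\Sigma_{m+1}$. In the first case $\sigma=g$. In the second case $\sigma=b_1gb_1'$, where $b_1,b_1'$ are the first separators of the two words.

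By \eqref{E:separator}, a second pinch forces $u=u'$ and $\sigma\in\Sigma_m$. Then $g=\sigma\in\Sigma_m$, contrary to our assumption. So each $w_u$ loses at most one letter at each end. Since $n\geq4$, Britton's lemma shows that the image lies outside $\Lambda$.

(ii) Put $p_0=y_0=e$. For $i\geq2$ consider
\[
g_i=p_{i-2}^{-1}p_i=y_{i-2}\,b_{i-1}\,y_{i-1}\,b_i,
\]
and call $y_{i-1}$ the \emph{core} of $g_i$. The even prefixes arise from the $g_i$ with $i$ even by a triangular change of generators. So it suffices to prove (ii) for these $g_i$, taken over all the words.

Consider a reduced product of these elements, their inverses, and elements $\sigma\in Z_{m+1}$, involving at least one $g_i$. There is no pinch at a junction $g\sigma g'$ or $g^{-1}\sigma g'^{-1}$. At a junction $g\sigma g'^{-1}$, the two cores are separated by an element $b\sigma b'$. By \eqref{E:separator}, this lies in $\Sigma_{m+1}$ only if $g=g'$ and $\sigma=e$, which is excluded.

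At a junction $g^{-1}\sigma g'$, the two cores are separated by $by^{-1}\sigma y'b'$, where each of $y,y'$ is a letter or $e$. If $y=y'$, this equals $b\sigma b'$, and we argue as before. If $y,y'$ are different letters, there is no pinch. If exactly one of them is $e$, there is no pinch because $b\sigma,\sigma b'\notin\Sigma_{m+1}$. So every core survives, and the product lies outside $\Lambda$.

(iii) The positions in $T$ all have the same parity. The argument for (ii) applies equally to the $g_i$ with $i\geq 3$ odd. So the elements $p_1^{-1}p_i$, for odd $i\geq3$, also freely generate a free group. A sum of $l$ free generators has norm at most $2\sqrt l$ in the regular representation \cite{AO76}. The term $p_1$, if present, adds at most $1$.
\end{proof}

Let $G$ be the direct limit of the system $(G_m,\iota_m)$. Any finite subset of $G_m$ lies in a multiple HNN extension of a finite subgroup of $\Lambda$, so $G$ is locally virtually free. The groups $G_m$ now play two roles: they are nested inside $G$, and they are factors of the amalgam $H$. When working inside $H$ we always write the maps $\iota_m$ explicitly.

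\subsection{The entropy estimate}

\begin{prop}\label{P:entropy}
We have $h(L(G))\leq4(D+1)\limsup_{m\to\infty}2^{-m}\log P_m$.
\end{prop}

\begin{proof}
Use $G$ itself as the generating family. Fix a finite $F\subseteq G$ and $\gamma\in(0,1)$. There is a constant $C_F\geq1$ such that, for all large $m$, each $g\in F$ is represented by a word in $\Lambda$ and $X_m^{\pm1}$ with at most $C_Fn_0\cdots n_{m-1}\leq C_FP_m$ letters. Fix such an $m$ and such words. Choose a finite group $\Lambda'\leq\Lambda$ containing $\Sigma_m$ and all elements of $\Lambda$ that occur in these words.

Let $\rho_n\colon\Lambda'\to\cU(n)$ be the sum of $\lfloor n/|\Lambda'|\rfloor$ copies of the regular representation and a trivial representation. Its commutant on $\Sigma_m$, namely $B_n=\rho_n(\Sigma_m)'$, has dimension $(4^{-m}+o(1))n^2$. For $Y\in\cU(B_n)^{X_m}$ and $g\in F$, let $g(Y)$ be the value of the word for $g$ at $\rho_n$ and $Y$.

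\emph{Claim: there is an $\cO$ such that, for all large $n$ and all $A\in\Gamma^{(n)}(\cO)$, there are $V\in\cU(n)$ and $Y\in\cU(B_n)^{X_m}$ with $\|VA_gV^*-g(Y)\|_2<\gamma$ for every $g\in F$.}

If not, a sequence of counterexamples defines an embedding of $L(G)$ into an ultraproduct $\prod_{l\to\omega}M_{n(l)}(\C)$ with $n(l)\to\infty$. Two embeddings of a finite-dimensional algebra in a $\mathrm{II}_1$ factor are unitarily conjugate. So after conjugating we may assume that the embedding agrees with $(\rho_{n(l)})_l$ on $\Lambda'$. The images of the letters in $X_m$ commute with the image of $\Sigma_m$. Averaging over $\Sigma_m$ shows that they lie in $\prod_{l\to\omega}B_{n(l)}$, so they lift to sequences of unitaries in $B_{n(l)}$. These lifts contradict the choice of the counterexamples, and the claim follows.

The set $\cU(B_n)^{X_m}$ lies in the unit ball of a real normed space of dimension $2|X_m|\dim B_n$, using the maximum of the operator norms. It therefore has a $\gamma/(C_FP_m)$-dense subset of size at most $(3C_FP_m/\gamma)^{2|X_m|\dim B_n}$. Replacing $Y$ by a nearby point of this subset changes each $g(Y)$ by at most $\gamma$. Since $|X_m|4^{-m}\leq2(D+1)2^{-m}$, we obtain
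\[
h_{5\gamma\sqrt{|F|}}(F)\leq4(D+1)\,2^{-m}\log(3C_FP_m/\gamma).
\]
Let $m\to\infty$, and then take the supremum over $\gamma$ and $F$.
\end{proof}

\section{Perturbing $G_m$ into $G_{m+1}$}\label{S:perturb}

Fix $m$, and set $H_m=G_m*_\Lambda G_{m+1}\leq H$. We will construct an automorphism of $L(H_m)$ that carries $\iota_m(g)$ close to $g$. Let $K$ be the kernel of the retraction $H_m\to G_{m+1}$ that equals $\iota_m$ on $G_m$. By Lemma \ref{L:words} (i), $K\cap G_m=\{e\}$.

\subsection{Trace-preserving flows}
Let $W$ be either $U_m$ or $V_m$. For $u\in W$ set $c_u=uw_u^{-1}\in K$. The subgroup $\langle G_{m+1},W\rangle$ of $H_m$ is obtained from $G_{m+1}$ by adjoining the elements $c_u$, subject only to their commuting with $\Sigma_m$. Hence
\[
\langle G_{m+1},W\rangle=\F(I)\rtimes G_{m+1},\qquad I=W\times G_{m+1}/\Sigma_m,
\]
where the free generator indexed by $i=(u,g\Sigma_m)$ is $c_i=gc_ug^{-1}$. We abbreviate $(u,\Sigma_m)$ to $u$.

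Let $s_i=\arg(c_i)$, with values in $(-\pi,\pi]$. The $s_i$ are free and uniformly distributed. For $f\in\R[I]$ put $s(f)=\sum_if(i)s_i$. Then $s(f)$ is a self-adjoint element of $L(K)$, and
\[
\tau(s(f))=0,\qquad\|s(f)\|_2\leq2\|f\|,\qquad gs(f)g^{-1}=s(gf)\quad(g\in G_{m+1}).
\]
A \emph{cocycle} is a map $\varphi\colon G_{m+1}\to\R[I]$ with $\varphi(gg')=\varphi(g)+g\varphi(g')$. Specifying a cocycle that vanishes on $\Lambda$ is the same as specifying a $\Sigma_{m+1}$-invariant vector $\varphi(x)$ for each $x\in X_{m+1}$.

\begin{prop}\label{P:flow}
Let $\varphi$ be a cocycle vanishing on $\Lambda$. There is a one-parameter group $(\alpha_t)_{t\in\R}$ of automorphisms of $L(H_m)$ with the following properties.
\begin{enumerate}[(i)]
\item $\alpha_t$ fixes $\Lambda$, the letters in $X_m\setminus W$, and the $s_u$ for $u\in W$. Moreover $\alpha_t(L(K))\subseteq L(K)$.
\item $\frac{d}{dt}\alpha_t(g)=\ii\,\alpha_t(s(\varphi(g)))\,\alpha_t(g)$ for all $g\in G_{m+1}$.
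\item $\|\alpha_1(w_u)-u\|_2\leq2\|\varphi(w_u)-\one_u\|$ for all $u\in W$.
\end{enumerate}
\end{prop}

\begin{proof}
We first work in $N=L(\F(I)\rtimes G_{m+1})$. Put $N_0=\Sigma_{m+1}'\cap N$. Choose a word representing each of the finitely many cosets that occur in the supports of the $\varphi(x)$, $x\in X_{m+1}$. For $Y\in N_0^{X_{m+1}}$, let $g(Y)$ be the value of the word $g$ at $Y$, with adjoints in place of inverses. Consider the equation
\begin{equation}\label{E:ODE}
Y_x'=\ii\,E_{N_0}\Big(\sum_{(u,g\Sigma_m)\in I}\varphi(x)(u,g\Sigma_m)\,g(Y)s_ug(Y)^*\Big)Y_x,\qquad Y_x(0)=x.
\end{equation}
This is a polynomial differential equation in a real Banach space, and the factor multiplying $\ii Y_x$ is self-adjoint. So $Y_x^*Y_x=1$, and $Y_x$ is unitary because $N$ is finite. The solution is therefore bounded, so it exists for all $t$, and it is real analytic. For unitary $Y$, the map $g\mapsto g(Y)$ is a representation of $G_{m+1}$. In that case the sum in \eqref{E:ODE} already lies in $N_0$, by the invariance of $\varphi(x)$.

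Let $\cB$ be the unital algebra generated by the $s_i$. It is the free algebra on these elements, because they are free and have diffuse distributions. The $*$-algebra $\cA=\bigoplus_{g\in G_{m+1}}\cB g$ is an algebraic crossed product, and it generates $N$. So $g\mapsto g(Y(t))$ and $s_u\mapsto s_u$ define a $*$-homomorphism $\alpha_t\colon\cA\to N$. Let $\partial$ be the derivative of $\alpha_t$ at $t=0$. By \eqref{E:ODE} and the cocycle identity, $\partial$ is the derivation of $\cA$ given by
\[
\partial g=\ii s(\varphi(g))g,\qquad\partial s_{(u,g\Sigma_m)}=\ii\,[s(\varphi(g)),s_{(u,g\Sigma_m)}].
\]
We have $\frac{d}{dt}\alpha_t=\alpha_t\circ\partial$, since this holds on generators.

We claim that $\tau\circ\partial=0$. The derivation $\partial$ preserves each $\cB g$, and $\tau$ vanishes on $\cB g$ for $g\neq e$. So it is enough to consider $\cB$. On any given element of $\cB$, $\partial$ agrees with a finite linear combination of derivations $\partial_{ij}$ with $i\neq j$. Here $\partial_{ij}$ sends $s_j$ to $\ii[s_i,s_j]$ and kills the other generators. By freeness, replacing $s_j$ by $e^{\ii ts_i}s_je^{-\ii ts_i}$ does not change the joint distribution of the generators. Differentiating gives $\tau\circ\partial_{ij}=0$, which proves the claim.

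For $a\in\cA$, all derivatives of positive order of the analytic function $t\mapsto\tau(\alpha_t(a))$ now vanish at $0$. So $\alpha_t$ preserves the trace and extends to an embedding of $N$. Uniqueness in \eqref{E:ODE} gives $\alpha_{t'}\alpha_t=\alpha_{t'+t}$, so these embeddings are automorphisms. For $g\in G_{m+1}$, all the elements $\partial^lg$ lie in $\cB g$. By analyticity, the Fourier coefficients of $\alpha_t(g)$ vanish outside $\F(I)g$. Thus $\alpha_t(g)g^{-1}\in L(K)$.

Since $H_m=\langle G_{m+1},W\rangle*_\Lambda\langle\Lambda,X_m\setminus W\rangle$, we may extend $\alpha_t$ to $L(H_m)$ by the identity on the second factor. The relation $\alpha_t(g)g^{-1}\in L(K)$ holds on a generating set of $H_m$. As $K$ is normal, it holds for all $g\in H_m$. This proves (i) and (ii). Finally,
\[
\frac{d}{dt}\big(e^{-\ii ts_u}\alpha_t(w_u)\big)=\ii\,e^{-\ii ts_u}\,\alpha_t\big(s(\varphi(w_u)-\one_u)\big)\,\alpha_t(w_u).
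\]
Integrating over $[0,1]$ and using $e^{\ii s_u}w_u=u$ gives (iii).
\end{proof}

\subsection{Small cocycles}
Let $\kappa$ be as in \eqref{E:word}, so that $\kappa=2$ if $W=U_m$ and $\kappa=k_m$ if $W=V_m$. The next lemma relies on the inequality $E/|Z_{m+1}|>|W|$, which says that there are slightly more unknowns than equations.

\begin{lem}\label{L:cocycle}
For every $\gamma>0$ there is a cocycle $\varphi$ vanishing on $\Lambda$ and on $x_0$ such that
\[
\|\varphi(x_j)\|\leq17D_m\kappa^{-1/2}\quad(1\leq j\leq E),\qquad\|\varphi(w_u)-\one_u\|<\gamma\quad(u\in W).
\]
\end{lem}

\begin{proof}
Write $Z=Z_{m+1}$, and let $P=F*Z$ be the group from Lemma \ref{L:words} (ii). Let $e_Z=\frac14\sum_{\sigma\in Z}\lambda(\sigma)$, acting on $\ell^2(P)$. Let $\cP_{u,j}$ be the set of the $\kappa$ prefixes $p_i$ of $w_u$ with $y_i=x_j$. Define
\[
J\colon(e_Z\ell^2(P))^E\to\ell^2(P)^W,\qquad(J\eta)_u=\sum_{j=1}^E\sum_{p\in\cP_{u,j}}\lambda(p)\eta_j.
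\]
We bound $J^*$ from below. Let $f_p$ be the projection onto the span of the reduced words of $F*Z$ that begin with the free generator $p$. These projections are pairwise orthogonal. Write $J^*=A+B$, where
\[
(A\xi)_j=\sum_{u\in W}\sum_{p\in\cP_{u,j}}e_Z\lambda(p^{-1})(1-f_p)\xi_u,\qquad
(B\xi)_j=\sum_{u\in W}\sum_{p\in\cP_{u,j}}e_Z\lambda(p^{-1})f_p\xi_u.
\]
The vector $\lambda(\sigma p^{-1})(1-f_p)\xi_u$ is supported on reduced words beginning with $\sigma p^{-1}$. These supports are disjoint for distinct pairs $(\sigma,p)$. Therefore
\[
\|A\xi\|^2=\frac14\sum_{u}\sum_{j}\sum_{p\in\cP_{u,j}}\|(1-f_p)\xi_u\|^2\geq\frac{\kappa E-1}{4}\|\xi\|^2\geq\kappa\Big(D_m+\frac18\Big)\|\xi\|^2,
\]
where the last step uses $E=4D_m+1$ and $\kappa\geq2$. Each $(B\xi)_j$ is a sum of $\kappa D_m$ terms. So by the Cauchy--Schwarz inequality,
\[
\|B\xi\|^2\leq\kappa D_m\sum_u\sum_j\sum_{p\in\cP_{u,j}}\|f_p\xi_u\|^2\leq\kappa D_m\|\xi\|^2.
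\]
It follows that
\[
\|J^*\xi\|\geq\sqrt\kappa\Big(\sqrt{D_m+\tfrac18}-\sqrt{D_m}\Big)\|\xi\|\geq\frac1{17}\sqrt{\kappa/D_m}\,\|\xi\|.
\]

Thus $J$ is onto, and every unit vector has a preimage of norm at most $17\sqrt{D_m/\kappa}$. For $v\in W$, let $\eta^v$ be such a preimage of the vector that is $\one_e$ in coordinate $v$ and zero elsewhere. Since $J$ has real matrix entries, we may take $\eta^v$ real.

The group $P$ commutes with $\Sigma_m$ and meets it trivially. So $\ell^2(P)$ embeds $P$-equivariantly in $\ell^2(G_{m+1}/\Sigma_m)$, as a subspace on which $\Sigma_m$ acts trivially. Set $\varphi(x_0)=0$ and
\[
\varphi(x_j)=\sum_{v\in W}\one_v\otimes\eta^v_j\in\ell^2(I).
\]
These vectors are $\Sigma_{m+1}$-invariant and have norm at most $17D_m\kappa^{-1/2}$. The $\ell^2(I)$-valued cocycle that they define satisfies
\[
\varphi(w_u)=\sum_ip_i\varphi(y_i)=\sum_{v\in W}\one_v\otimes(J\eta^v)_u=\one_u.
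\]
To finish, truncate each $\varphi(x_j)$ to a sufficiently large finite $\Sigma_{m+1}$-invariant subset of $I$.
\end{proof}

\subsection{One step}
We need to record the first-order part of a perturbation separately from its error.

\begin{defn}
Let $\Theta$ be an automorphism of $L(H_m)$ and let $q>0$. An element $g\in G_m$ is \emph{$q$-matched} by $\Theta$ if there is a self-adjoint $\delta\in L(H_m)$ with
\[
E_{L(G_m)}(\delta)=0,\qquad\|\delta\|_2^2\leq q,\qquad\|\Theta(\iota_m(g))-e^{\ii\delta}g\|_1\leq q.
\]
\end{defn}

Unitaries satisfy $\|v-v'\|_2^2\leq2\|v-v'\|_1$. So if $g$ is $q$-matched, then
\begin{equation}\label{E:matched}
\|\Theta(\iota_m(g))-g\|_2\leq\sqrt{2q}+\sqrt q\leq3\sqrt q.
\end{equation}

\begin{prop}\label{P:step}
Let $q_m=2^{18}D_m^4/k_m$. There is an automorphism $\Theta_m$ of $L(H_m)$ that fixes $\cR$ and by which every letter of $X_m$ is $q_m$-matched.
\end{prop}

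\begin{proof}
Apply Lemma \ref{L:cocycle} and Proposition \ref{P:flow} twice, with $\gamma=q_m/4$. The case $W=U_m$ gives an automorphism $\alpha$, the time-one map, which fixes $V_m$ and satisfies
\[
\|\alpha(w_u)-u\|_2\leq q_m/2\qquad(u\in U_m).
\]
The case $W=V_m$ gives a cocycle $\varphi$ and a flow $(\beta_t)$ with
\[
\|\beta_1(w_v)-v\|_2\leq q_m/2\qquad(v\in V_m).
\]
Set $\Theta_m=\alpha\circ\beta_1$. Each $v\in V_m$ is then $q_m$-matched, with $\delta=0$.

Now let $u\in U_m$, and put $\xi(t)=\beta_t(s(\varphi(w_u)))$. This is a self-adjoint element of $L(K)$ with trace zero. The word $w_u$ has $2E\leq10D_m$ letters other than $x_0$. Hence
\[
\|\xi(t)\|_2\leq2\cdot10D_m\cdot17D_mk_m^{-1/2}=:\theta,\qquad\text{and}\qquad\theta^2\leq q_m/2.
\]
The unitary $z(t)=\beta_t(w_u)w_u^{-1}$ satisfies $z'=\ii\xi z$ and $z(0)=1$. So $\|z(t)-1\|_2\leq t\theta$. With $\delta_0=\int_0^1\xi(t)\,dt$, we get
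\[
\|z(1)-1-\ii\delta_0\|_1\leq\int_0^1\|\xi(t)\|_2\|z(t)-1\|_2\,dt\leq\frac{\theta^2}2,\qquad
\|e^{\ii\delta_0}-1-\ii\delta_0\|_1\leq\frac{\theta^2}2.
\]
Thus $\|\beta_1(w_u)-e^{\ii\delta_0}w_u\|_1\leq q_m/2$. Apply $\alpha$ and put $\delta=\alpha(\delta_0)$. Then $\|\Theta_m(w_u)-e^{\ii\delta}u\|_1\leq q_m$ and $\|\delta\|_2^2\leq q_m$. Finally, $\delta\in L(K)$ has trace zero and $K\cap G_m=\{e\}$, so $E_{L(G_m)}(\delta)=0$.
\end{proof}

\subsection{Propagation to earlier letters}
For $j<m$, regard $G_j$ as a subgroup of $G_m$ by means of $\iota_{m-1}\cdots\iota_j$. By the triangle inequality, a word of length $n$ magnifies displacements by a factor of at most $n$. That bound is too weak to give finite entropy. The next lemma improves it to roughly $\sqrt n$.

\begin{lem}\label{L:propagate}
Let $j<m$. If every letter of $X_{j+1}$ is $q$-matched by $\Theta_m$, then every letter of $X_j$ is $L_jq$-matched by $\Theta_m$.
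\end{lem}

\begin{proof}
Let $\varrho$ be the representation of $G_m$ on $\ell^2(H_m\setminus G_m)$ by conjugation. The stabilizer of $g\in H_m\setminus G_m$ lies in $G_m\cap gG_mg^{-1}$. This group fixes two distinct vertices of the Bass--Serre tree of $H_m$, hence fixes an edge. So it is conjugate into $\Lambda$, and is amenable. Thus $\varrho$ is weakly contained in the regular representation, and the bound in Lemma \ref{L:words} (iii) holds with $\varrho$ in place of $\lambda$.

For each $y\in X_{j+1}$, let $\delta_y$ witness that $y$ is $q$-matched. Let $w=b_1y_1\cdots b_ny_n$ be the word \eqref{E:word} for a letter of $X_j$, and put $\xi_i=p_i\delta_{y_i}p_i^{-1}$. Since $\Theta_m\iota_m$ is the identity on $\Lambda$, replacing one letter at a time gives
\begin{equation}\label{E:telescope}
\|\Theta_m(\iota_m(w))-e^{\ii\xi_1}\cdots e^{\ii\xi_n}w\|_1\leq nq.
\end{equation}
For an interval $T\subseteq\{1,\dots,n\}$, put $\xi_T=\sum_{i\in T}\xi_i$ and $T_y=\{i\in T:y_i=y\}$. Set $a=9|X_{j+1}|$. Then
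\begin{equation}\label{E:sqrt}
\|\xi_T\|_2\leq\sum_{y\in X_{j+1}}\Big\|\sum_{i\in T_y}\varrho(p_i)\Big\|\,\|\delta_y\|_2\leq3\sqrt q\sum_y|T_y|^{1/2}\leq(a|T|q)^{1/2}.
\end{equation}

For self-adjoint $\xi,\xi'$, the derivative of $e^{-\ii t(\xi+\xi')}e^{\ii t\xi}e^{\ii t\xi'}$ has $\|\cdot\|_1$-norm at most $t\|[\xi,\xi']\|_1$ for $t\geq 0$. Hence
\begin{equation}\label{E:Trotter}
\|e^{\ii\xi}e^{\ii\xi'}-e^{\ii(\xi+\xi')}\|_1\leq\tfrac12\|[\xi,\xi']\|_1\leq\|\xi\|_2\|\xi'\|_2.
\end{equation}
We claim that, with the product taken in increasing order,
\begin{equation}\label{E:dyadic}
\Big\|\prod_{i\in T}e^{\ii\xi_i}-e^{\ii\xi_T}\Big\|_1\leq\frac{aq}2\,|T|\,\lceil\log_2|T|\rceil.
\end{equation}
This is trivial if $|T|=1$. Otherwise split $T$ into consecutive intervals $T',T''$ of sizes $\lceil|T|/2\rceil$ and $\lfloor|T|/2\rfloor$. By induction, the errors for $T'$ and $T''$ add up to at most $\frac{aq}2|T|(\lceil\log_2|T|\rceil-1)$. By \eqref{E:sqrt} and \eqref{E:Trotter}, merging the two exponentials costs at most $aq(|T'||T''|)^{1/2}\leq\frac{aq}2|T|$. This proves \eqref{E:dyadic}.

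Take $\delta=\xi_1+\dots+\xi_n$. Then $E_{L(G_m)}(\delta)=0$, and $\|\delta\|_2^2\leq anq\leq L_jq$ by \eqref{E:sqrt}. By \eqref{E:telescope} and \eqref{E:dyadic}, and since $4\leq n\leq n_j$,
\[
\|\Theta_m(\iota_m(w))-e^{\ii\delta}w\|_1\leq nq+\tfrac a2\,n\lceil\log_2n\rceil q\leq an(\log_2n)q\leq L_jq.\qedhere
\]
\end{proof}

By Proposition \ref{P:step} and Lemma \ref{L:propagate}, every letter of $X_j$ with $j\leq m$ is $P_mq_m$-matched by $\Theta_m$. The choice of $k_m$ in \eqref{E:parameters} gives $P_mq_m\leq\eps^24^{-m-1}/16$. So \eqref{E:matched} yields
\begin{equation}\label{E:summable}
\|\Theta_m(\iota_m(x))-x\|_2\leq2^{-m-1}\eps\qquad\text{for all }x\in X_j\subseteq G_m,\ j\leq m.
\end{equation}

\section{Proofs of the main theorems}\label{S:proofs}

\subsection{Proof of Theorem \ref{T:general}}
Identify $M$ with $L(H)$ by Lemma \ref{L:ambient}. Extend each $\Theta_m$ to an automorphism of $M$ by the identity on the remaining factors of the amalgam $H$. Put $\Psi_m=\Theta_0\Theta_1\cdots\Theta_{m-1}$, with $\Psi_0$ the identity. Let $\pi_m$ be the restriction of $\Psi_m$ to $L(G_m)$. For $g\in G_m$,
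\[
\|\pi_{m+1}(\iota_m(g))-\pi_m(g)\|_2=\|\Theta_m(\iota_m(g))-g\|_2.
\]
Now view the $G_m$ as subgroups of $G$. By \eqref{E:summable}, the limit $\pi(g)=\lim_m\pi_m(g)$ exists in $\|\cdot\|_2$ for every letter $g$, and hence for every $g\in G$. The map $\pi$ is a homomorphism into $\cU(M)$, and $\tau(\pi(g))=0$ for $g\neq e$. So it extends to an embedding of $L(G)$.

(i) Each $\pi_m$ fixes $\cR$. Summing \eqref{E:summable} over $m$ gives the estimate on $X_0$.

(ii) This follows from Proposition \ref{P:entropy} and Lemma \ref{L:growth}.

(iii) Every nontrivial element of $\Lambda*\F_{4D+2}$ has infinitely many $\Lambda$-conjugates, so $\cR'\cap M=\C$. Hence $L(G)$ is a $\mathrm{II}_1$ factor and $\pi(L(G))$ is irreducible in $M$.

For finite generation we use a matrix packing argument of the kind in \cite{She09}. The algebra $L(G_m)$ is generated by $\cR$ and the $4^m|X_m|$ elements $xf=fxf$, where $x\in X_m$ and $f$ is a minimal projection of $L(\Sigma_m)$. Let $r_m=\lceil(4^m|X_m|)^{1/2}\rceil$. Then $r_m4^{-m}\to0$, so there is an infinite $S\subseteq\N$ with $\sum_{m\in S}r_m4^{-m}\leq1$. Choose pairwise orthogonal projections $f_{m,l}\in\cR$ of trace $4^{-m}$, for $m\in S$ and $1\leq l\leq r_m$.

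For $m\in S$, use partial isometries in $\cR$ to move the elements $xf$ into distinct blocks $f_{m,l}L(G)f_{m,l'}$. Let $z_m$ be the sum of the results, normalized to have norm one. Then $\cR$ and $z_m$ generate $L(G_m)$. The $z_m$ lie in pairwise orthogonal corners cut out by projections of $\cR$. So $\cR$ and $\sum_{m\in S}z_m$ generate $L(G)$. Since $\cR$ is finitely generated, so is $L(G)$.

(iv) We have $H=G_m*_\Lambda H''$ for a subgroup $H''\leq H$. So the inclusion $L(G_m)\leq L(G)$ extends to an embedding of $M$ into
\[
L(G)*_{\cR}M\cong L(G)*L(\F_{4D+2}).
\]
By Lemma \ref{L:Popa}, it extends to an embedding $\sigma_m\colon M\to L(G)^\omega$, where $\omega$ is a fixed free ultrafilter on $\N$. Put $\rho_m=\sigma_m\Psi_m^{-1}$. Then $\rho_m(\pi_m(g))=g$ for $g\in G_m$. Hence, for every $g\in G$,
\[
\|\rho_m(\pi(g))-g\|_2=\|\pi(g)-\pi_m(g)\|_2\to0.
\]
So $\rho=(\rho_m)_{m\to\omega}$ is an embedding $M\to(L(G)^\omega)^\omega$, and $\rho\circ\pi$ is the diagonal embedding. \qed

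\subsection{Proofs of Theorem \ref{T:main} and Corollary \ref{C:main}}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $D=1$, so that $M=L(\Lambda*\F_6)\cong L(\F_7)$. By Lemma \ref{L:Popa}, \eqref{E:existential} and P3,
\[
h(W^*(a_1,a_2):M)=h(L(\F_2))=\infty.
\]
Apply Theorem \ref{T:general} with $\eps$ small, and let $Q_0=\pi(L(G))$. By Lemma \ref{L:semicont} we can arrange that $h(Q_0:M)>6c$. Then $Q_0\leq M$ is a finitely generated, irreducible, existential subfactor, and $c_0=h(Q_0)$ satisfies $6c<c_0<\infty$.

Put $s=\sqrt{c_0/c}$ and $Q=Q_0^s\leq M^s$. By P4, $h(Q)=c$. The inclusion $Q\leq M^s$ is again irreducible and existential. Since $s>1$, the factor $Q$ is generated by a corner isomorphic to $Q_0$ together with finitely many partial isometries. So it is finitely generated.

We have $M^s\cong L(\F_t)$ with $t=1+6/s^2\in(1,2)$. By \eqref{E:Dykema}, we may write
\[
L(\F_r)=M^s*B,\qquad B=(L^\infty[0,1]\oplus\C)*L(\F_{r-2}).
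\]
By Lemma \ref{L:Popa}, $M^s\leq L(\F_r)$ is existential, and therefore so is $Q\leq L(\F_r)$. Now \eqref{E:existential} gives $h(Q:L(\F_r))=c$. The relative commutant of a diffuse subalgebra of $M^s$ in $M^s*B$ lies in $M^s$ \cite[Theorem 1.1]{IPP08}. So $Q'\cap L(\F_r)=\C$.

Finally, $Q$ is nonamenable by P3. The value $\infty$ is attained by $L(\F_r)$ itself. No other values occur, by \eqref{E:CPE}; for $r=\infty$ see \cite[Section 2.3]{HJK25}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
The subfactors in Theorem \ref{T:main} are nonamenable, and they are pairwise nonisomorphic for different values of $c$. Parts (i) and (iii) follow from P3, since $h(Q)<\infty$. If $Q^s\cong Q$, then P4 gives $s^{-2}c=c$, so $s=1$. This is (ii), as observed in \cite[Corollary 1.4]{HJK21}.
\end{proof}

\subsection{Proof of Theorem \ref{T:dense}}
Write $L(\F_r)=\cR*L(\F_d)$ with $d=r-1$. We claim that for each $\gamma>0$ there is an embedding
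\[
\nu\colon\cR*L(\F_\infty)\to\cR*L(\F_d)
\]
that fixes $\cR$ and satisfies $\|\nu(a_j)-a_j\|_2<\gamma$ for $j\leq d$. If $d=\infty$, take the identity.

Otherwise, write $a_1=\exp(2\pi\ii\sum_l2^{-l}\omega_l)$, where the $\omega_l\in W^*(a_1)$ are independent binary digits. Form a Haar unitary $a'$ from the digits $\omega_1,\dots,\omega_n$ followed by $\omega_{n+1},\omega_{n+3},\dots$. Form a Haar unitary $v$ from the digits $\omega_{n+2},\omega_{n+4},\dots$. For large $n$ we have $\|a'-a_1\|_2<\gamma$. The unitaries $a'$ and $v$ are independent and generate $W^*(a_1)$. So
\[
\cR*L(\F_d)=L(\Z^2*\Lambda*\F_{d-1}),\qquad\Z^2=\langle a',v\rangle.
\]
In this group, $\langle a'\rangle$ and the conjugates $v^l(\Lambda*\F_{d-1})v^{-l}$, $l\geq0$, generate their free product. Let $\nu$ send $a_1$ to $a'$, fix $a_2,\dots,a_d$, and send $a_{d+l}$ to a Haar unitary in $v^l\cR v^{-l}$ for $l\geq1$. This proves the claim.

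Approximate the elements of $\Omega$ to within $\eps/2$ by $*$-polynomials in $\cR$ and $a_1,\dots,a_k$, where $k\leq d$ is finite and $k\geq 1$. Apply Theorem \ref{T:general} with $D=k$ and with $\gamma$ in place of $\eps$. Set $Q=\nu(\pi(L(G)))$. This algebra contains $\cR$, and it contains unitaries within $2\gamma$ of $a_1,\dots,a_k$. So for small $\gamma$ we have $\|x-E_Q(x)\|_2<\eps$ for all $x\in\Omega$.

The subfactor $Q$ is irreducible because it contains $\cR$, and $h(Q)<\infty$ by Theorem \ref{T:general} (ii). It is nonamenable because $G$ contains $\F_2$. So $0<h(Q:L(\F_r))\leq h(Q)$ by \eqref{E:CPE} and P1. \qed

\section{Closing remarks}\label{S:close}

In \cite{HJK25}, the statement \eqref{E:CPE} is compared with the complete positive entropy of Bernoulli shifts. Theorem \ref{T:main} extends that comparison, since a Bernoulli shift of infinite entropy also has factors of every finite positive entropy. The analogue of Sinai's theorem would say that every $Q\leq L(\F_r)$ with $h(Q:L(\F_r))>c>0$ has a subalgebra $Q_1$ with $h(Q_1:L(\F_r))=c$. We do not know whether this holds.

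Finite entropy in the presence of $L(\F_r)$ also occurs for subfactors that are themselves free group factors. In Theorem \ref{T:general} with $D=1$, the algebra $N=\pi(L(G_0))$ is isomorphic to $L(\F_3)$, so $h(N)=\infty$. Yet $h(N:M)\leq h(L(G))<\infty$ by P1.

Finally, our groups $G$ are not finitely generated, although their von Neumann algebras are. We do not know whether a finitely generated group can have $0<h(L(G))<\infty$. Subfactors of free group factors have the Haagerup property, so the question in \cite{HJK21} of whether a property (T) factor can have positive entropy is not affected by these examples.

\end{document}
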